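\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\frg{\mathfrak g}
\def\frk{\mathfrak k}
\def\frp{\mathfrak p}
\def\frt{\mathfrak t}
\def\rk{\operatorname{rk}}
\def\Hom{\operatorname{Hom}}
\def\<{\langle}
\def\>{\rangle}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Question}[equation]{Question}

\begin{document}

\title{Area-Extremality of Compact Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goette and Semmelmann stated that a metric with non-negative curvature
operator is area-extremal if the universal covering is homeomorphic to a
symmetric space $G/K$ of compact type with $\rk G-\rk K\le1$. In odd
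dimensions their proof has a known gap. We give a short proof that closes
the gap unless the universal covering has a non-round odd-dimensional sphere
as a de~Rham factor. For such a factor we need an extra hypothesis, so we do
not obtain the statement at full strength. The same construction shows that
every symmetric space of compact type is area-extremal, whatever the ranks.
\end{abstract}

\maketitle

It is easy to raise the scalar curvature of a positively curved manifold by
shrinking it. Gromov asked in~\cite{Gr} for which metrics it cannot be raised
without shrinking some area, and he expected symmetric spaces to be examples.
Let $(M,g)$ be compact and connected, with scalar curvature~$\kappa$ and Ricci
curvature~$\rho$. Let $\mathcal M(g)$ be the set of metrics~$\bar g$ with
$|X\wedge Y|_{\bar g}\ge|X\wedge Y|_g$ for all tangent vectors $X$,~$Y$. We
are interested in the following property of~$g$.
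\begin{itemize}
\item[(E)] If $\bar g\in\mathcal M(g)$ has scalar curvature
$\bar\kappa\ge\kappa$, then $\bar\kappa=\kappa$. If in addition $\rho>0$ and
$2\rho-\kappa<0$, then $\bar g=g$.
\end{itemize}
The first half of~(E) is called \emph{area-extremality}. If~(E) holds on a
finite covering of~$M$, then it holds on~$M$.

Llarull treated round spheres~\cite{Ll}, and Min-Oo treated Hermitian
symmetric spaces~\cite{MO}. The main theorem of Goette and
Semmelmann~\cite{GS} asserts~(E) for all oriented~$M$ with non-negative
curvature operator whose universal covering is homeomorphic to a symmetric
space $G/K$ of compact type with $\rk G-\rk K\le1$. Their proof is complete if
$\rk G=\rk K$. Otherwise they multiply~$M$ by an even-dimensional sphere and
use a mod~2 index, assuming that complex conjugation preserves each
irreducible summand of the spinor module. This can fail: on $S^3\times S^6$ it
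exchanges the two summands. Goette pointed out the gap
in~\cite[Section~2]{Go2}. What survives is the case of dimension $4l+1$ with a
non-zero mod~2 index, such as the Kervaire semi-characteristic.

Later, Li, Su and Wang used spectral flow to treat odd-dimensional strictly
convex hypersurfaces~\cite{LSW}. Lockman and Zeidler~\cite{LZ} and Frenck,
Schick and Sch\"onlinner~\cite{FSS} extended this to products. To say which
cases we can handle, we recall the classification.

\begin{Theorem}[\cite{GM}, \cite{T}, \cite{CC}, \cite{BW}]\label{Class}
A compact, simply connected, irreducible Riemannian manifold with non-negative
curvature operator is a symmetric space, or homeomorphic to a sphere, or
K\"ahler and biholomorphic to a complex projective space.
\end{Theorem}

Our main result is the following.

\begin{Theorem}\label{Main}
Let $(M,g)$ be compact and connected with non-negative curvature operator, and
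let its universal covering be homeomorphic to a symmetric space $G/K$ of
compact type with $\rk G-\rk K\le1$. If the universal covering has a de~Rham
factor~$M_1$ that is homeomorphic to an odd-dimensional sphere, assume one of
the following.
\begin{enumerate}
\item Up to scaling and diffeomorphism, the metric of~$M_1$ lies in a certain
$C^2$-neighbourhood of the round metric, which depends only on $\dim M_1$.
\item $M_1$ is isometric to a convex hypersurface of Euclidean space.
\item Some finite covering of~$M$ is oriented of dimension $4l+1$, and the sum
of its even Betti numbers is odd.
\end{enumerate}
Then $g$ has property~\textup{(E)}.
\end{Theorem}

\emph{This falls short of the statement in~\cite{GS}}, which does not assume
any of (1)--(3). Already for an arbitrary metric with non-negative curvature
operator on~$S^3$, we know neither a proof nor a counterexample. General
metrics on odd-dimensional spheres are also listed as an open problem
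in~\cite{FSS}. Case~(2) is essentially contained in \cite{LSW} and~\cite{FSS},
and case~(3) in~\cite{GS}. To our knowledge, case~(1) is new, and so are the
non-spherical symmetric factors that the mod~2 index misses, such as the
Grassmannian of oriented 3-planes in~$\R^8$.

For symmetric metrics, the condition on the ranks turns out to be unnecessary.

\begin{Theorem}\label{AllRanks}
Every locally symmetric space of compact type is area-extremal. In
dimension~$\ge3$, the conditions $\bar g\in\mathcal M(g)$ and
$\bar\kappa\ge\kappa$ imply $\bar g=g$.
\end{Theorem}

This includes bi-invariant metrics on compact semisimple Lie groups, which Sun
and Dai compared with left-invariant metrics in~\cite{SD}.

As in \cite{Ll} and~\cite{GS}, we apply the Bochner-Lichnerowicz-Weitzenb\"ock
(BLW) formula to a twisted harmonic spinor. The estimate is that of~\cite{GS},
with the Bianchi identity used as by Listing~\cite{Li}. We reduce it to one
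Cauchy-Schwarz inequality, which holds for a convex set of twisting
curvatures. Convexity lets us move the connection around a loop, along which
exactly one eigenvalue crosses zero. So we need no decomposition of the spinor
module, no real spinors and no stabilisation, and we compute no characteristic
classes.

The use of loops goes back to Vafa and Witten~\cite{VW} and, for scalar
curvature rigidity, to~\cite{LSW}. Our loops are built from flat connections
on homogeneous bundles, which Goette used for eigenvalue estimates
in~\cite{Go1}. They are modelled on the odd generators of the $K$-theory of
symmetric spaces~\cite{Mi}. Families over tori were used in \cite{LZ}
and~\cite{FSS}.

Section~\ref{EstSect} contains the estimate, Lemma~\ref{Estimate}. In
Section~\ref{IndSect} we find the harmonic spinors and prove both theorems.
The last subsection is needed only for Theorem~\ref{AllRanks}.


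\section{The Curvature Estimate}\label{EstSect}

In this section, $(M,g)$ is compact and connected, of dimension~$m$, with
non-negative curvature operator.

\subsection{Admissible Dirac Bundles}\label{AdmSubs}
At each point, non-negativity provides 2-forms~$\omega_k$ with
\begin{equation}\label{Squares}
  g(R_{X,Y}Z,U)=-\sum_k\omega_k(X,Y)\,\omega_k(Z,U)\;.
\end{equation}
Then $\sum_k|\omega_k|_g^2=\kappa/2$, and the first Bianchi identity reads
$\sum_k\omega_k\wedge\omega_k=0$. Let $\bar g$ be any metric, with orthonormal
base~$\bar e_i$ and Clifford multiplication~$\bar c$. A 2-form acts by the
skew-adjoint map
$\bar c(\omega)=\sum_{i<j}\omega(\bar e_i,\bar e_j)\,
\bar c(\bar e_i)\bar c(\bar e_j)$, and
$\bar c(\omega)^2=\bar c(\omega\wedge\omega)-|\omega|_{\bar g}^2$. Hence, in
every Clifford module,
\begin{equation}\label{Bianchi}
  \sum_k|\bar c(\omega_k)\psi|^2=\sum_k|\omega_k|_{\bar g}^2\,|\psi|^2\;.
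\end{equation}

A Dirac bundle~$\E$ over $(M,g)$ is a Hermitian bundle with a skew-adjoint
Clifford multiplication~$c$ and a compatible unitary connection. Locally, it
is a sum of twisted spinor bundles $S\otimes E$. The curvature of~$S$ is
$-\frac12\sum_k\omega_k\otimes c(\omega_k)$. Subtracting this from the
curvature of~$\E$ leaves the \emph{twisting curvature}~$F$, which is defined
globally even if $M$ is not spin. We call~$\E$ \emph{admissible} if at each
point, for some choice of the~$\omega_k$, there are endomorphisms~$P_k$ with
\begin{equation}\label{Adm}
  F=\sum_k\omega_k\otimes P_k\qquad\text{and}\qquad
  \sum_k|P_k\psi|^2\le\frac\kappa8\,|\psi|^2\quad\text{for all }\psi\;.
\end{equation}
For example, consider $\Lambda^*T^*M\otimes\C$, regarded as the Clifford
algebra acting on itself from the left. Here $P_k$ is right multiplication
by~$\frac12\omega_k$. This bundle is admissible by~\eqref{Bianchi} for
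$\bar g=g$.

Given another metric~$\bar g$, let $A\colon(TM,g)\to(TM,\bar g)$ be the
positive $g$-symmetric isometry. We use~$A$ to identify the local spinor
bundles of the two metrics, and we keep the connection on~$E$. This turns~$\E$
into a Dirac bundle over $(M,\bar g)$ with the same twisting curvature. Its
connection~$\bar\nabla$ and its Dirac operator~$\bar D$ depend continuously
on~$\bar g$. If $F$ is as in~\eqref{Adm}, then the BLW formula
\cite[II.8.17]{LM} becomes
\begin{equation}\label{BLW}
  \bar D^2=\bar\nabla^*\bar\nabla+\frac{\bar\kappa}4
    +\sum_k\bar c(\omega_k)P_k\;.
\end{equation}

\begin{Lemma}\label{Estimate}
Let $\E$ be admissible, let $\bar g\in\mathcal M(g)$ satisfy
$\bar\kappa\ge\kappa$, and let $0\ne\psi\in\ker\bar D$. Then $\psi$ is
parallel, it gives equality in~\eqref{Adm} everywhere, and
$\bar\kappa=\kappa$. If $\rho>0$ and $2\rho-\kappa<0$, then $\bar g=g$.
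\end{Lemma}

\subsection{The Inequality}
Choose a $g$-orthonormal base~$e_i$ and numbers $\mu_1\ge\dots\ge\mu_m>0$ such
that the vectors $\bar e_i=\mu_ie_i$ are $\bar g$-orthonormal. Then
$\mu_i\mu_j\le1$ for $i\ne j$. Let $s_{ij}=\sum_k\omega_k(e_i,e_j)^2$ denote
the sectional curvatures of~$g$. We have
\begin{equation}\label{Area}
  \sum_k|\omega_k|_{\bar g}^2=\sum_{i<j}\mu_i^2\mu_j^2\,s_{ij}\le\frac\kappa2\;.
\end{equation}
The Cauchy-Schwarz inequality, together with \eqref{Bianchi}, \eqref{Adm}
and~\eqref{Area}, gives
$$\Bigl|\sum_k\<P_k\psi,\bar c(\omega_k)\psi\>\Bigr|
  \le\sqrt{\frac\kappa8}\,\sqrt{\frac\kappa2}\;|\psi|^2
  =\frac\kappa4\,|\psi|^2\;.$$
By~\eqref{BLW},
$$0=\int_M|\bar D\psi|^2
  \ge\int_M\Bigl(|\bar\nabla\psi|^2+\frac{\bar\kappa-\kappa}4\,|\psi|^2\Bigr)
  \ge0\;.$$
So $\psi$ is parallel and has no zeros. It follows that $\bar\kappa=\kappa$,
and that equality holds everywhere in \eqref{Adm} and~\eqref{Area}.

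\subsection{The Case of Equality}
Equality in~\eqref{Area} means that $\mu_i\mu_j=1$ whenever $s_{ij}>0$. Assume
that $\rho>0$ and $2\rho-\kappa<0$. Because
$2\sum_{1<i<j}s_{ij}=\kappa-2\rho(e_1,e_1)>0$, there are indices $1<i<j$ with
$$1=\mu_i\mu_j\le\mu_2^2\le\mu_1\mu_2\le1\;.$$
Thus $\mu_1=1$. Because $\rho(e_m,e_m)>0$, there is an index~$j$ with
$1=\mu_j\mu_m\le\mu_m$. Therefore all~$\mu_i$ equal~$1$, and
Lemma~\ref{Estimate} is proved.\qed


\section{The Existence of Harmonic Spinors}\label{IndSect}

By Lemma~\ref{Estimate}, property~(E) follows if for each~$\bar g$ we can find
an admissible Dirac bundle with $\ker\bar D\ne0$. All manifolds below are
compact and connected, with non-negative curvature operator.

\subsection{The Euler Characteristic and the Semi-Characteristic}
We begin with the two cases that go back to~\cite{GS}.

\begin{Proposition}\label{Euler}
Property~\textup{(E)} holds if $\chi(M)\ne0$. It also holds if $M$ is oriented
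of dimension $4l+1$ and $\sum_jb_{2j}(M)$ is odd.
\end{Proposition}

\begin{proof}
Take $\E=\Lambda^*T^*M\otimes\C$. The straight line from $\bar g$ to~$g$
deforms~$\bar D$ into $d+d^*$. Hence $\bar D$, as an operator from even to odd
forms, has index~$\chi(M)$. In the second case, let~$\tau$ be the real
Clifford volume element. Then $\tau\bar D$ is a real skew-adjoint operator on
even forms. The parity of the dimension of its kernel is a deformation
invariant, so it equals that of $\sum_jb_{2j}(M)$, see \cite[II.7.7]{LM}.
\end{proof}

The same argument applies to parallel Dirac subbundles of $\Lambda^*T^*M$.
Thus (3) in Theorem~\ref{Main} can be replaced by the index condition
of~\cite[Section~2]{Go2}.

\subsection{Loops of Connections}
Let $D_t$, $t\in[-1,1]$, be a continuous path of Dirac operators whose ends are
conjugate under a unitary bundle automorphism. Its \emph{spectral flow} is the
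net number of eigenvalues that pass from negative to non-negative values. It
vanishes if all~$D_t$ are invertible, and it is constant under deformations
through paths of this kind \cite[Section~7]{APS}.

By an \emph{admissible loop} we mean a Clifford module bundle with a continuous
path of admissible connections~$\nabla^t$, $t\in[-1,1]$, such that
$\nabla^{-1}$ and~$\nabla^1$ are conjugate under a unitary Clifford-linear
automorphism.

\begin{Proposition}\label{Loop}
Let $M=M_0\times M_1$ be a Riemannian product, where $M_0$ may be a point.
Assume that $\chi(M_0)\ne0$ and that $M_1$ carries an admissible loop with
non-zero spectral flow. Then $M$ has property~\textup{(E)}.
\end{Proposition}

\begin{proof}
Let the loop live on~$\E_1$, with Dirac operators~$D_{1,t}$, and let
$\varepsilon=(-1)^{\deg}$ on $\Lambda^*T^*M_0$. On
$\E=\Lambda^*T^*M_0\otimes\E_1$, put
$c(X_0+X_1)=c(X_0)\otimes1+\varepsilon\otimes c(X_1)$. Both sides of the
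inequality in~\eqref{Adm} are additive under products, so we obtain an
admissible loop on~$M$. Its Dirac operators are
$$D_t=(d+d^*)\otimes1+\varepsilon\otimes D_{1,t}\;.$$
The two summands anticommute. Hence $D_t$ is invertible on the orthogonal
complement of the kernel of the first summand. On this kernel it equals
$\varepsilon\otimes D_{1,t}$. So the spectral flow of~$D_t$ is $\chi(M_0)$
times that of~$D_{1,t}$, and it is non-zero.

Now deform $g$ linearly into~$\bar g$. The automorphism that closes the loop
is Clifford-linear, so it conjugates the two ends for every metric. The
spectral flow does not change, and therefore some~$\bar D_t$ has a kernel.
\end{proof}

\subsection{Symmetric Spaces}\label{SymSubs}
Consider a simply connected symmetric space $G/K$ of compact type, where $G$
is the universal covering of the connected isometry group, and put
$r=\rk G-\rk K$. For Theorem~\ref{Main} we only need $r=1$. Let
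$\frg=\frk\oplus\frp$ be the eigenspaces of the involution~$\theta$. Then
$\frk=[\frp,\frp]$, and the metric comes from a scalar product on~$\frg$ that
is invariant under $G$ and~$\theta$. If $f_k$ is an orthonormal base of~$\frk$,
then \eqref{Squares} holds with $\omega_k(X,Y)=\<[X,Y],f_k\>$.

We use the following standard facts, see~\cite{Kn}. The centraliser in~$\frg$
of a maximal abelian subalgebra $\frt\subset\frk$ is a Cartan subalgebra. A
generic element of~$\frt$ therefore selects positive roots for both $G$
and~$K$, with half sums $\delta_G$ and~$\delta_K$. The positive roots of~$K$
are restrictions of positive roots of~$G$. The involution fixes~$\delta_G$ and
permutes the fundamental weights of~$G$, with exactly $r$ orbits of length
two. We identify the restriction of a weight~$\xi$ to~$\frt$ with
$\xi'=\frac12(\xi+\theta\xi)$. On an irreducible $\frk$-module of highest
weight~$\mu$, the Casimir operator $C=-\sum_kf_k^2$ acts by
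$|\mu+\delta_K|^2-|\delta_K|^2$.

Let $S$ be an irreducible complex Clifford module of~$\frp$. Then $f_k$ acts
on~$S$ by $\frac12c(\omega_k)$, so $C=\kappa/8$ on~$S$ by~\eqref{Bianchi}. The
weights of~$S$ are the sums $\frac12\sum\pm\beta$ over the positive
weights~$\beta$ of $\frp\otimes\C$, and each choice of signs occurs $2^{[r/2]}$
times. Hence $S$ is self-dual, and it contains the irreducible module of
highest weight $\delta_G-\delta_K$ exactly $2^{[r/2]}$ times. In particular,
we recover Parthasarathy's identity~\cite{Pa}
\begin{equation}\label{Parth}
  \frac\kappa8=|\delta_G|^2-|\delta_K|^2\;.
\end{equation}

Pick one fundamental weight~$\lambda_i$ from each orbit of length two, and put
$$\nu=\delta_G-\lambda_1'-\dots-\lambda_r'\;.$$
Since $\delta_G$ is the sum of all fundamental weights, each of them appears
in~$\nu$ with coefficient $1$ or~$\frac12$. So $\nu$ is strictly dominant
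for~$G$, and hence for~$K$. It is also integral for~$K$, being the restriction
of $\delta_G-\sum_i\lambda_i$. Thus there is an irreducible unitary
$\frk$-module~$W$ of highest weight $\nu-\delta_K$. All weights of $S\otimes W$
are congruent to $\delta_G+\nu-2\delta_K$ modulo restricted roots, so
$S\otimes W$ integrates to a $K$-module. Let $(V_i,\pi_i)$ be the irreducible
$G$-module of highest weight~$\lambda_i$. Put $V_I=\bigotimes_{i\in I}V_i$ and
$V=V_{\{1,\dots,r\}}$.

\begin{Lemma}\label{Casimir}
We have $C\le\kappa/8$ on $W\otimes V$, and $C<\kappa/8$ on $W\otimes V_I$ for
every proper subset~$I$ of $\{1,\dots,r\}$. The space
$N=(S\otimes W\otimes V)^K$ has dimension~$2^{[r/2]}$.
\end{Lemma}

\begin{proof}
Fix any~$I$ and put $\lambda=\sum_{i\in I}\lambda_i$. The highest weight of an
irreducible summand of $W\otimes V_I$ has the form $\nu-\delta_K+\xi'$ for a
weight~$\xi$ of~$V_I$. On this summand, $C=|\nu+\xi'|^2-|\delta_K|^2$. We claim
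that
\begin{equation}\label{Top}
  |\nu+\xi'|<|\nu+\lambda'|\qquad\text{if }\xi\ne\lambda\;.
\end{equation}
First, $\<\nu,\xi'\>=\<\nu,\xi\><\<\nu,\lambda\>=\<\nu,\lambda'\>$, because
$\nu$ is strictly dominant. Next, choose~$w$ in the Weyl group of~$G$ such that
$w\xi'$ is dominant. As $\theta$ preserves both the orbit of~$\xi'$ and the
dominant chamber, it fixes~$w\xi'$. Since $w\xi$ is again a weight of~$V_I$,
$$|\xi'|^2=\<w\xi,w\xi'\>\le\<\lambda,w\xi'\>=\<\lambda',w\xi'\>
  \le|\lambda'|\,|\xi'|\;.$$
So $|\xi'|\le|\lambda'|$, and \eqref{Top} follows.

If $I$ is a proper subset, then $\delta_G$ is the sum of the strictly dominant
vector $\nu+\lambda'$ and a non-zero dominant vector, so
$|\nu+\lambda'|<|\delta_G|$. Otherwise $\nu+\lambda'=\delta_G$. Together
with~\eqref{Parth}, this proves both inequalities. Moreover, the
$\kappa/8$-eigenspace of~$C$ in $W\otimes V$ is the irreducible module
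generated by the product of the highest weight vectors. It has highest weight
$\delta_G-\delta_K$. Every element of $N\cong\Hom_\frk(S,W\otimes V)$ takes
values in this eigenspace, so $\dim N=2^{[r/2]}$.
\end{proof}

\begin{Proposition}\label{SymLoop}
If $r=1$, then $G/K$ carries an admissible loop with spectral flow~$\pm1$.
\end{Proposition}

\begin{proof}
Let $\nabla$ denote the canonical connection on homogeneous bundles. On
$G\times_KV$, consider
$$\nabla^t_X=\nabla_X+t\,\pi_V(X)\qquad\text{for }X\in\frp\;.$$
The form~$\pi_V$ is parallel, so the curvature of~$\nabla^t$ is
$-(1-t^2)\,\pi_V([X,Y])$. Thus $\nabla^{-1}$ and~$\nabla^1$ are flat, and they
are unitarily conjugate because $G/K$ is simply connected. Tensoring with
$G\times_K(S\otimes W)$ gives a loop of Dirac bundles with
$$-P_k=(1-t^2)\,\pi_{W\otimes V}(f_k)+t^2\,\pi_W(f_k)\;.$$
The expression $\sum_k|P_k\psi|^2$ is convex in the~$P_k$. By
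Lemma~\ref{Casimir}, the loop is admissible, and the inequality
in~\eqref{Adm} is strict if $t\ne0$ and $\psi\ne0$.

Now apply Lemma~\ref{Estimate} with $\bar g=g$. It shows that $D_t$ is
invertible for $t\ne0$, and that $\ker D_0$ consists of the parallel sections.
Since the holonomy algebra is the image of $[\frp,\frp]=\frk$, these sections
form the line~$N$. We have
$$D_t=D_0+t\,\Phi\qquad\text{with}\qquad\Phi=\sum_jc(e_j)\,\pi_V(e_j)\;.$$
The endomorphism~$\Phi$ is parallel, so it acts on~$N$ by a real number~$a$,
and $a\ne0$ because $D_1$ is invertible. On~$N^\perp$, all~$D_t$ are
invertible. Hence $ta$ is the only eigenvalue that crosses zero.
\end{proof}

\subsection{Odd-Dimensional Spheres}
We now deform the loop of the round sphere. Case~(2) below uses the
connections of~\cite{LSW}.

\begin{Proposition}\label{Sphere}
Let $g$ be a metric on a sphere of odd dimension~$\ge3$ that satisfies
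\textup{(1)} or~\textup{(2)} of Theorem~\ref{Main}. Then $g$ carries an
admissible loop with spectral flow~$\pm1$.
\end{Proposition}

\begin{proof}
Let $S$ be the spinor bundle. We take $\E=S\otimes S$ and vary the connection
on the second factor. For a Euclidean hypersurface with shape operator~$B$, put
\begin{equation}\label{Hyp}
  \nabla^t_X=\nabla_X+\frac t2\,c(BX)\;.
\end{equation}
By the equations of Gauss and Codazzi, the curvature of~$\nabla^t$ is $1-t^2$
times that of~$\nabla$. The ends are flat, so we obtain a loop. For a convex
hypersurface, $P_k=-\frac12(1-t^2)\,c(\omega_k)$, and the loop is admissible
by~\eqref{Bianchi}. On the round unit sphere, $B=\mathrm{id}$ is parallel, and
the parallel sections of $S\otimes S$ form a line. So the last paragraph of
the previous proof applies and gives spectral flow~$\pm1$. Any convex
hypersurface can be deformed radially into a round sphere, and the
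loops~\eqref{Hyp} follow the deformation. This settles case~(2).

In case~(1), let $g$ be $C^2$-close to the round unit metric~$g_0$. Identify
the spinor bundles as in Section~\ref{AdmSubs}. Let $\nabla^{g,t}$ be given
by~\eqref{Hyp} for the metric~$g$ and $B=\mathrm{id}$. Its curvature is that
of~$\nabla$ plus $\frac{t^2}2\,c(X\wedge Y)$. If we choose the~$\omega_k$ to be
orthogonal eigenforms of the curvature operator, with
eigenvalues~$|\omega_k|^2$, then
$$P_k=-\frac12\Bigl(1-\frac{t^2}{|\omega_k|^2}\Bigr)\,c(\omega_k)\;.$$
By~\eqref{Bianchi}, this is admissible as long as all eigenvalues
are~$\ge\frac12$. To close the path, put
$$\nabla^t=(1-\varphi(t))\,\nabla^{g,t}+\varphi(t)\,\nabla^{g_0,t}
  \qquad\text{with}\qquad\varphi(t)=\max(0,2|t|-1)\;.$$
The ends are flat, and nothing changes for $|t|\le\frac12$. For
$|t|\ge\frac12$, the curvature of~$\nabla^t$ is uniformly close to that
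of~$\nabla^{g_0,t}$, which satisfies~\eqref{Adm} for~$g_0$ with an extra factor
$(1-t^2)^2\le\frac9{16}$ on the right. This strict inequality persists for~$g$
near~$g_0$, because the curvature operator is invertible. Thus the loop is
admissible. Deforming $g$ to~$g_0$ shows that its spectral flow is~$\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
In case~(3), apply Proposition~\ref{Euler} to the given covering. Otherwise we
may assume that $M$ is simply connected. If $\rk G=\rk K$, then $\chi(M)\ne0$,
and Proposition~\ref{Euler} applies again.

Let $\rk G-\rk K=1$. The rational homotopy of a compact connected Lie group
lies in odd degrees, and its dimension is the rank. The exact homotopy
sequence therefore gives
$$\rk G-\rk K=\sum_j(-1)^{j+1}\dim\bigl(\pi_j(G/K)\otimes\mathbb Q\bigr)\;.$$
So the rank difference is a homotopy invariant, and it is additive under
products. By Theorem~\ref{Class}, each de~Rham factor of~$M$ is homeomorphic to
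a symmetric space. Exactly one factor~$M_1$ has rank difference~$1$, and the
product~$M_0$ of the others has $\chi(M_0)\ne0$. Again by Theorem~\ref{Class},
$M_1$ is symmetric or homeomorphic to an odd-dimensional sphere.
Proposition~\ref{SymLoop} or~\ref{Sphere} provides a loop on~$M_1$, and
Proposition~\ref{Loop} completes the proof.
\end{proof}

The same proof would give the full statement of~\cite{GS} if the following
question had a positive answer.

\begin{Question}
Does every metric with non-negative curvature operator on a sphere of odd
dimension~$\ge3$ carry an admissible loop with non-zero spectral flow?
\end{Question}

\subsection{Higher Rank Difference}
For $r\ge2$, we replace the loop by a torus. The fact $a\ne0$ is replaced by a
standard parity argument of Borsuk-Ulam type. We write~$K^0$ for complex
$K$-theory with compact supports.

\begin{Lemma}\label{Parity}
Let $n\ge1$ and $d=2^{n-1}$. Let $a\colon\R^{2n}\to\Hom(\C^d,\C^d)$ be a linear
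map such that $a(x)$ is invertible for $x\ne0$. Then the class of~$a$ in
$K^0(\R^{2n})\cong\Z$ is odd.
\end{Lemma}

\begin{proof}
Let $\Z_2$ act on $\R^{2n}=\C^n$ and on the target~$\C^d$ by the sign
character~$\eta$, and trivially on the source. Then $a$ is equivariant. By the
equivariant Thom isomorphism~\cite{At}, its class is $(p+q\eta)\,b$ with
$p$, $q\in\Z$, where the Thom class~$b$ restricts to $(1-\eta)^n=d\,(1-\eta)$
at the origin. The class of~$a$ also restricts to $d\,(1-\eta)$, so $p-q=1$. If
we forget the action, we obtain the odd number $p+q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{AllRanks}]
We may assume that $M=G/K$ is as in Section~\ref{SymSubs}. If $\dim M\ge3$,
then $\rho>0$ and $2\rho-\kappa<0$, because the eigenvalues of~$\rho$ are
positive and have multiplicity at least two. So it suffices to prove~(E). By
Proposition~\ref{Euler}, we may assume that $r\ge1$.

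For $t\in[-1,1]^r$, equip $G\times_K(S\otimes W\otimes V)$ with the connection
$\nabla_X+\sum_it_i\,\pi_i(X)$. The unitary automorphisms of the bundles
$G\times_KV_i$ that conjugate $t_i=-1$ to $t_i=1$ identify opposite faces of
the cube. They act on different tensor factors, so we get a family over the
torus~$T^r$. We have
$$-P_k=\pi_W(f_k)+\sum_i(1-t_i^2)\,\pi_i(f_k)
  =\sum_I\,\prod_{i\in I}(1-t_i^2)\prod_{i\notin I}t_i^2\;
     \pi_{W\otimes V_I}(f_k)\;.$$
This is a convex combination, in which some proper subset~$I$ occurs if
$t\ne0$. As in the proof of Proposition~\ref{SymLoop}, all these connections
are admissible, $D_t$ is invertible for $t\ne0$, and $\ker D_0=N$. Moreover,
$D_t$ preserves~$N$ and acts there by an endomorphism~$\Phi_t$ that is linear
in~$t$.

If $r=2n$, then $\dim M$ is even, and we grade by $S=S^+\oplus S^-$. The family
$D_t^+$ has an index in $K^0(T^r)$. For $t\ne0$, the map
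$\Phi_t\colon N^+\to N^-$ is invertible, so $\dim N^\pm=2^{n-1}$. If $r=2n-1$,
we use the family $D_t+is$ over $T^r\times\R$ instead. It acts on~$N$ by
$\Phi_t+is$, and $\dim N=2^{n-1}$.

In both cases, the family is invertible away from the origin, and near the
origin it is invertible on~$N^\perp$. Its index is therefore the image of a
class as in Lemma~\ref{Parity}, under the inclusion of a small ball into the
parameter manifold. The Chern character shows that this inclusion is injective
on~$K^0$, so the index is non-zero. It does not change if we deform $g$
into~$\bar g$. Hence some~$\bar D_t$ has a kernel, and Lemma~\ref{Estimate}
gives~(E).
\end{proof}


\end{document}
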